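\documentclass[12pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[The higher rank Greenfield--Wallach and Katok problems]
{On the higher rank Greenfield--Wallach \\ and Katok problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent An action of $\R^k$ on a closed manifold $M$, generated by commuting
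vector fields $X_1,\dots,X_k$, gives rise to a system of cohomological equations
$$
X_iu=f_i\,,\qquad i=1,\dots,k\,,
$$
to its analogues in higher degree, and to the \emph{orbitwise Laplacian}
$L=-\sum X_i^2$. The action is \emph{cohomology-free (CF)} if its cohomology
reduces to constants in every degree. It is \emph{globally hypoelliptic (GH)}
if $u$ is smooth whenever $Lu$ is smooth.

For flows the two properties are equivalent \cite{CC}, \cite{F}. Greenfield and
Wallach \cite{GW} and Katok \cite{K} conjectured that they characterize
Diophantine linear flows on tori. This was proved in dimension three, that is,
for orbits of codimension two, by Forni \cite{F}, Kocsard \cite{Ko} and
Matsumoto \cite{Ma}.

For $k\geq 2$ there are (GH) translation actions on nilmanifolds other than
tori \cite{CR}, \cite{CR2}, \cite{D}. Damjanovi\'c, Tanis and Wang conjectured
that every homogeneous (GH) action of $\R^k$ is conjugate to a translation
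action on a nilmanifold of step $r\leq k$ (\cite{DTW}, Conjecture 2). Sandfeldt
asked whether every (GH) action, homogeneous or not, is a translation action on
a nilmanifold. He proved that this is so if $M$ is a nilmanifold, if its first
Betti number is at least $\dim M-1$, or if the orbits have codimension one
(\cite{S}, Theorem B).

Our first result extends the method of \cite{F} to codimension two in every
rank. An action has \emph{moderate growth} if its derivative transverse to the
orbits is polynomially bounded on \emph{some} sequence of orbit balls of
diverging radii. It is \emph{super-recurrent} if, at \emph{all} large time
scales and apart from exact periods, nearly all points come back
superpolynomially close to themselves. See Definitions \ref{def:mod} and
\ref{def:rec}. Throughout the paper, manifolds are closed, connected and
orientable, and actions are smooth and locally free.

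\begin{theorem}\label{thm:A}
An action of $\R^k$ with orbits of codimension at most $2$ is smoothly
conjugate to a translation action on a nilmanifold, and is both (CF) and (GH),
in each of the following cases:
\begin{enumerate}
\item[(a)] it is (CF) and has moderate growth;
\item[(b)] it is (CF) and its orbits are of the form $\R^j\times\T^{k-j}$ with
$j\leq 2$;
\item[(c)] it is (GH) and is not super-recurrent.
\end{enumerate}
\end{theorem}

\noindent For (CF) actions the codimension cannot be increased. From
codimension three on, the higher rank analogue of Katok's conjecture fails
among homogeneous actions, and so does the equivalence of (CF) and (GH).

\begin{theorem}\label{thm:B}
For all $k\geq 2$ and $q\geq 3$ there is a homogeneous (CF) action of $\R^k$ of
codimension $q$ which is not (GH). It has elements of positive entropy, and the
fundamental group of the manifold is not virtually nilpotent.
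\end{theorem}

\noindent Finally we determine the relation between rank and step.

\begin{theorem}\label{thm:C}
A nilmanifold which carries a (GH) translation action of $\R^2$ has step at
most $2$. For all $k\geq 3$ and $r\geq 2$ there is a (GH) translation action of
$\R^k$ on a nilmanifold of step $r$.
\end{theorem}

\noindent The first statement was expected in \cite{DTW}, \S 2.3. Since the
step is determined by the fundamental group, the second one disproves
Conjecture 2 of \cite{DTW}. It also disproves the conjecture of Cygan and
Richardson \cite{CR}, \cite{CR2} on globally hypoelliptic systems, in the form
recalled in \cite{DTW}, Conjecture 3, which implies $r\leq k$.

These results have two limits. Theorem \ref{thm:C} refutes the bound on the
step, and says nothing against the prediction that homogeneous (GH) actions
live on nilmanifolds. Theorem \ref{thm:A} falls short of a complete answer to
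Sandfeldt's question in codimension two: we have not excluded super-recurrent
actions with $j\geq 3$ whose derivative grows superpolynomially on every large
orbit ball.

The proof of Theorem \ref{thm:A} follows the plan of \cite{F}. By solving
cohomological equations one normalizes a coframe. Either its structure
functions become constant, and the action is homogeneous, or a contact form
appears, and the theorem of Taubes \cite{T} gives a closed orbit. In higher
rank the contact $3$-manifold has to be found. We obtain it as a fiber of the
fibration of F. and J. Rodriguez Hertz \cite{HH}. The obstruction to this lies
in the first cohomology with coefficients in the conormal bundle, and the main
new step is a vanishing theorem for that group (\S\ref{sec:V}). Case (c) is
reduced to case (a) by unique continuation of harmonic functions along the
orbits (\S\ref{sec:GH}).

It was known that Weyl chamber flows have constant \emph{first} cohomology
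\cite{KS} without being (GH) (\cite{DTW}, \S 2.4). They are not minimal, so
they are not (CF). For flows on nilmanifolds the bound $r\leq k$ is due to
Flaminio and Forni \cite{FF}. A construction of (GH) actions on nilmanifolds of
higher step is announced in the introduction of \cite{S}, without a statement
on their rank.

\section{Cohomology-free actions}

\noindent Let $\{\phi_t\}$ be an action of $\R^k$ on $M$, let $n=\dim M$ and
$q=n-k$. A \emph{module} is a real vector space $W$ with commuting operators
$X_1,\dots,X_k$. Its cohomology $H^*(W)$ is that of the complex
$$
C^*(W)={\textstyle\bigwedge^*}(\R^k)^*\otimes W\,,\qquad
\delta=\sum e^i\wedge X_i\,.
$$
Thus $H^0(W)$ is the space of invariants, a $1$-cocycle is a tuple $(c_i)$ with
$X_ic_j=X_jc_i$, and $H^k(W)=W/\sum X_iW$. The cohomology vanishes if some
$X_i$ is invertible. It also vanishes if a sum $\sum_{i\in I}X_i^2$ is
invertible, since such a sum is homotopic to zero. On tensor fields $X_i$ acts
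by Lie derivative.

\begin{definition}
The action is \emph{cohomology-free (CF)} if the inclusion of the constants
$\R\to C^\infty(M)$ induces an isomorphism in cohomology.
\end{definition}

\noindent We will use the following standard fact. If a complex of Fr\'echet
spaces has finite dimensional cohomology, then its differentials have closed
range, and the cohomology of the dual complex is the dual of its cohomology.

\begin{proposition}\label{prop:dyn}
A (CF) action preserves a volume form $\omega$ of total mass $1$, which spans
the space of invariant distributions. The action is uniquely ergodic and
minimal. If $\phi_t$ has a fixed point, it is the identity. The inclusion of
the constants in the distributions $\mathcal D'(M)$ induces an isomorphism in
cohomology.
\end{proposition}

\begin{proof}
We argue as for flows \cite{K}. Let $w$ be a volume form and write $X_iw=f_iw$.
Then $(f_i)$ is a cocycle, so $f_i=X_iu+c_i$ with $c_i\in\R$. The form
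$\omega=e^{-u}w$ satisfies $X_i\omega=c_i\omega$, and integration gives
$c_i=0$. As $H^k(C^\infty(M))=\R$, every invariant distribution is a multiple
of $\omega$. Every non-empty closed invariant set carries an invariant measure,
so it equals $M$. This applies to the fixed point set of $\phi_t$. The last
statement follows by duality.
\end{proof}

\noindent Let $N$ be the normal bundle of the orbits. Let $V$ be the module of
smooth sections of $N^*$, that is, of $1$-forms which vanish on all the $X_i$.
The $q$-form
$$
\Omega=\imath_{X_k}\cdots\imath_{X_1}\omega
$$
is closed and invariant, and it trivializes $\bigwedge^qN^*$. We fix $1$-forms
$\theta_1,\dots,\theta_k$ with $\theta_j(X_i)=\delta_{ij}$. Note that
$X_i\theta_j\in V$. Let $A_t(y)$ be the map induced by $D\phi_t(y)$ on $N$.

\begin{definition}\label{def:mod}
The action has \emph{moderate growth} if there are $a>0$, points $y_m\in M$ and
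radii $R_m\to\infty$ such that $\|A_t(y_m)\|\leq R_m^a$ for all $|t|\leq R_m$.
\end{definition}

\noindent The next lemma is a general form of the computation in \cite{F},
\S 5.3.

\begin{lemma}\label{lemma:frame}
Suppose that the action is (CF) and has a \emph{triangular coframe}, that is, a
coframe $\eta_1,\dots,\eta_n$ such that each $X_i\eta_j$ is a combination of
$\eta_1,\dots,\eta_{j-1}$ with smooth coefficients. Then $M=\Gamma\backslash G$,
where $\Gamma$ is a cocompact lattice in a simply connected Lie group $G$, and
the $X_i$ are $\operatorname{ad}$-nilpotent elements of its Lie algebra $\g$.
\end{lemma}

\begin{proof}
Let $U$ be a finite dimensional module on which the $X_i$ are nilpotent. It has
a filtration with trivial quotients. By the five lemma,
\begin{equation}\label{eq:U}
H^*(U)\to H^*(C^\infty(M)\otimes U)\quad\text{is an isomorphism.}
\end{equation}
Suppose by induction that $\eta_1,\dots,\eta_{j-1}$ span such a module $U$ over
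$\R$. Then $(X_i\eta_j)_i$ is a $1$-cocycle with values in
$C^\infty(M)\otimes U$. By \eqref{eq:U}, after adding to $\eta_j$ an element of
$C^\infty(M)\otimes U$, we have $X_i\eta_j\in U$ for all $i$. The coframe is
still triangular. In the end it spans a nilpotent module $E$.

The restriction of $d$ to $E$ is an invariant element of
$C^\infty(M)\otimes\operatorname{Hom}(E,\bigwedge^2E)$, and each $X_i$ is an
invariant element of $C^\infty(M)\otimes E^*$. By \eqref{eq:U} in degree $0$,
they have constant coefficients. Hence the dual frame spans a Lie algebra $\g$
which contains the $X_i$ as $\operatorname{ad}$-nilpotent elements. It
integrates to a transitive, locally free action of $G$.
\end{proof}

\begin{proposition}\label{prop:nil}
A (CF) action of codimension $q\leq2$ with a triangular coframe is smoothly
conjugate to a translation action on a nilmanifold.
\end{proposition}

\begin{proof}
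We show that $G$ is nilpotent. Let $\fs$ be the quotient of $\g$ by its radical
and suppose that $\fs\neq0$. The images of the $X_i$ span an abelian subalgebra
of codimension at most $2$ which consists of nilpotent elements. It is
isotropic for the Killing form, so $\dim\fs-2\leq\frac12\dim\fs$. Hence
$\dim\fs=3$, the subalgebra is a line, and $\fs=\mathfrak{sl}_2(\R)$.

Let $S$ be the quotient of $G$ by its radical. Since $S$ has no compact factor,
the image $\Gamma_S$ of $\Gamma$ is discrete (\cite{R}, Corollary 8.27). So $M$
fibers over the closed manifold $\Gamma_S\backslash S$, and the $X_i$ project
to multiples of a horocycle vector field. Pull back a function from the base,
write it as $\sum X_iu_i+c$, and integrate over the fibers. We find that the
horocycle flow is (CF). This contradicts the theorem of \cite{GW}, \S 2, by
which the torus is the only compact quotient of a $3$-dimensional group with a
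homogeneous (CF) flow.

Thus $\g$ is solvable, and the $X_i$ belong to its nilradical. By Mostow's
theorem (\cite{R}, Theorem 3.3) the orbits of the nilradical in $M$ are closed.
By minimality the nilradical is all of $G$.
\end{proof}

\noindent By Proposition \ref{prop:dyn}, all points have the same stabilizer
$\Gamma_0\subset\R^k$. Let $H_0$ be its linear span. The torus $H_0/\Gamma_0$
acts freely on $M$, and $\R^k/H_0\cong H_0^\perp$ acts freely on the quotient
manifold. We call this action the \emph{free quotient}. Its module of functions
is a direct summand of $C^\infty(M)$ on which $H_0$ acts trivially, so the free
quotient is again (CF). The cocycle $A_t$ is pulled back from the free
quotient. Hence the action has moderate growth if its free quotient does.

\section{Globally hypoelliptic actions}\label{sec:GH}

\begin{definition}(\cite{D}, \cite{DTW}, \cite{S})
The action is \emph{globally hypoelliptic (GH)} if a distribution $\mathcal D$
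is given by a smooth $n$-form whenever $\mathcal D\circ L$ is.
\end{definition}

\noindent If there is an invariant volume form, then $L$ is symmetric, and the
condition says that $u$ is smooth whenever $Lu$ is. Let $C^\infty_0(M)$ be the
space of smooth functions of zero average. The argument of \cite{CC}, \cite{F}
has the following extension.

\begin{theorem}[\cite{D}, \cite{DTW}, \cite{S}]\label{thm:L}
A (GH) action preserves a volume form, and $L$ is an automorphism of the
Fr\'echet space $C_0^\infty(M)$. In particular the action is (CF).
\end{theorem}

\noindent On nilmanifolds there is a simple converse.

\begin{lemma}\label{lemma:heat}
A translation action on a nilmanifold is (GH) if every $f\in C_0^\infty(M)$ is
of the form $\sum X_if_i$ with $f_i$ smooth.
\end{lemma}

\begin{proof}
The adjoint action is unipotent, so there is $b>0$ such that
$\|f\circ\phi_t\|_{C^s}\leq C_s(1+|t|)^{bs}\|f\|_{C^s}$ for all $s$. Let
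$p_\tau$ be the heat kernel of $\R^k$ and let
$P_\tau f=\int p_\tau(t)\,f\circ\phi_t\,dt$. If $f\in C_0^\infty(M)$, then by
iteration $f=\sum_{|\alpha|=m}X^\alpha f_\alpha$ for every $m$. Integration by
parts gives $\|P_\tau f\|_{C^s}=O(\tau^{(bs-m)/2})$ as $\tau\to\infty$. Hence
$v=\int_0^\infty P_\tau f\,d\tau$ is smooth and $Lv=f$.

Now let $u$ be a distribution such that $f=Lu$ is smooth. Then $f$ has zero
average, and $u-v$ vanishes on $LC^\infty(M)=C_0^\infty(M)$. So $u-v$ is
constant.
\end{proof}

\noindent For a free action and a Riemannian distance on $M$, let
$$
E(K,R)=\{y\in M:\ \operatorname{dist}(\phi_ty,y)>R^{-K}
\text{ for all }1\leq|t|\leq R\}\,.
$$

\begin{definition}\label{def:rec}
A (CF) action is \emph{super-recurrent} if, for every $K>0$, the sets $E(K,R)$
of its free quotient have volume less than $R^{-K}$ for all large $R$.
\end{definition}

\begin{proposition}\label{prop:growth}
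Consider a free, volume preserving action with $k\geq2$ and $q=2$ such that $L$
is an automorphism of $C_0^\infty(M)$. If it is not super-recurrent, then it
has moderate growth.
\end{proposition}

\begin{proof}
Fix $K$ such that $E=E(K,R)$ has volume at least $R^{-K}$ for a sequence of
radii $R\to\infty$. Fix $\sigma$ such that
$\|u\|_{C^2}\leq C\|Lu\|_{C^\sigma}$ on $C_0^\infty(M)$, and let
$\kappa=K(\sigma+1)$. Let $a$ be large in terms of $\kappa$ and $k$, and set
$$
\Lambda=R^a\,,\qquad \ell=\Lambda^{-14}\,,\qquad T=R^{1/100}\,.
$$
The constants $c,C>0$ below do not depend on $R$, and $R$ is large.

\smallskip
\noindent\emph{Three non-recurrent points.} Since the action is free, every
point has a chart $(\tau,z)\in\{|\tau|<5\}\times D$, with $D\subset\R^2$ open,
in which $X_i=\partial/\partial\tau_i$ and $\omega=d\tau\,dz$. Finitely many
boxes $\{|\tau|\leq1\}\times Q$, with $Q\subset D$ a closed square, cover $M$.
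By Fubini's theorem, in one of them some slice $\{\tau=\mathrm{const}\}$
contains a square of side between $\ell/2$ and $\ell$ in which $E$ has relative
area at least $cR^{-K}$. We translate $\tau$ so that the slice is $\{\tau=0\}$.
The square contains points $y_j=(0,z_j)\in E$, $j=0,1,2$, which span a triangle
of area at least $cR^{-K}\ell^2$.

We claim that $\|A_t(y_0)\|<\Lambda=T^{100a}$ for $|t|\leq T$. This will prove
the proposition. Suppose not, and let $t_0$ be a vector of least norm with
$\|A_{t_0}(y_0)\|=\Lambda$. Then $|t_0|\leq T$, and $|t_0|\to\infty$ with $R$.

\smallskip
\noindent\emph{A contracted vector.} As $A_t$ preserves $\Omega$, we have
$\|A_t(y_0)^{\pm1}\|\leq C\Lambda$ on the segment $[0,t_0]$. The map $D\phi_t$
fixes the $X_i$. Since $X_i\theta_j\in V$, its off-diagonal block is
$O(T\Lambda)$. Hence $\|D\phi_t(y_0)^{\pm1}\|\leq\Lambda^3$ on the segment.
Choose a unit vector $v''\in\R^2$ with $|A_{t_0}(y_0)v''|\leq C/\Lambda$. Choose
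$v'\in\R^k$ so that, for $v=(v',v'')$, all the $\theta_j$ vanish on
$D\phi_{t_0}(y_0)v$. Then $|v'|\leq\Lambda^3$ and
\begin{equation}\label{eq:contr}
|D\phi_t(y_0)v|\leq C/\Lambda\qquad\text{for }|t-t_0|\leq1\,.
\end{equation}
Write $v''=c_1(z_1-z_0)+c_2(z_2-z_0)$, with $|c_j|\leq CR^K/\ell$.

\smallskip
\noindent\emph{A harmonic function.} Let $\psi$ be a smooth radial function on
$\R^k$ of integral $1$, and $\chi$ a smooth radial function on $\R^2$ equal to
$1$ near $0$, both supported in the unit ball. Let $\rho=cR^{-K}$ with $c$
small, and
$$
f(\tau,z)=\psi(\tau)\,\chi\Big(\frac{z-z_0}{\rho}\Big)\,
\langle z-z_0,v''\rangle\,.
$$
This function has zero average, and $u=L^{-1}f$ satisfies
$\|u\|_{C^2}\leq CR^{K\sigma}$. Let
$$
w(t)=\sum_{j=1,2}c_j\big(u(\phi_ty_j)-u(\phi_ty_0)\big)
+\sum_iv_i'\,X_iu(\phi_ty_0)\,.
$$
Suppose that $|t|\leq R-1$ and that $\phi_ty_j=(\tau,z)$ lies in the support of
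$f$. Then $\phi_{t-\tau}y_j$ is within $R^{-K}$ of $y_j\in E$. So $|t-\tau|<1$,
hence $|t|<2$ and $\phi_ty_j=(t,z_j)$. It follows that $-\Delta w=\psi$ on
$\{|t|\leq R-1\}$. Let $\Phi$ be the radial fundamental solution of $-\Delta$.
Then $w=\Phi*\psi+h$, where $h$ is harmonic on that ball and
\begin{equation}\label{eq:h}
|h|\leq CR^{\kappa+14a}\,.
\end{equation}
Outside the unit ball $\Phi*\psi=\Phi$.

Next we bound $w(t)$ for $|t-t_0|\leq1$. Go from $0$ to $t$ through $t_0$ in
$O(T)$ steps of length at most $1$. At each step the deviation $x$ of a nearby
orbit from that of $y_0$ is transformed by the derivative, with an error
$O(|x|^2)$. The derivative between any two of these times is $O(\Lambda^6)$.
By induction on the steps, the orbit of $y_j$ stays within $C\Lambda^3\ell$ of
the orbit of $y_0$, and it differs from its linear approximation by at most
$CT\Lambda^6(\Lambda^3\ell)^2\leq\Lambda^{13}\ell^2$. Therefore
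$w(t)=du(D\phi_t(y_0)v)+O(R^\kappa\Lambda^{13}\ell)$, and by \eqref{eq:contr}
\begin{equation}\label{eq:w}
|w(t)|\leq CR^{\kappa-a}\qquad\text{for }|t-t_0|\leq1\,.
\end{equation}

\smallskip
\noindent\emph{Conclusion.} Let $\nu=\lceil2\kappa+28a\rceil$, and let
$\partial$ be the derivative in the direction of $t_0/|t_0|$. The interior
estimates for harmonic functions, with \eqref{eq:h} and \eqref{eq:w}, give
$$
|\partial^\nu\Phi(t_0)|\leq|\partial^\nu w(t_0)|+|\partial^\nu h(t_0)|
\leq CR^{\kappa-a}+CR^{-\nu/2}\,.
$$
On the other hand, since $k\geq2$,
$$
|\partial^\nu\Phi(t_0)|\geq c\,|t_0|^{2-k-\nu}\geq cR^{-(\nu+k)/100}\,.
$$
For $a$ large we have $(\nu+k)/100<\min\{a-\kappa,\nu/2\}$, and we reach a
contradiction as $R\to\infty$.
\end{proof}

\section{The conormal bundle}\label{sec:V}

\noindent In this section the action is (CF) and $q=2$. For $\beta,\beta'\in V$
we define a function $\{\beta,\beta'\}$ by
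$\beta\wedge\beta'=\{\beta,\beta'\}\,\Omega$. The operators $X_i$ are skew for
the bilinear form $\int_M\{\beta,\beta'\}\,\omega$. This form therefore induces
pairings
\begin{equation}\label{eq:pair}
H^p(V)\times H^{k-p}(V)\to\R\,.
\end{equation}

\begin{lemma}\label{lemma:dual}
The spaces $H^p(V)$ are finite dimensional, the pairings \eqref{eq:pair} are
perfect, and $\sum(-1)^p\dim H^p(V)=0$.
\end{lemma}

\begin{proof}
We use the usual filtration of the de Rham complex $F^0$ of a foliated
manifold. Let $F^1$ be the ideal generated by $V$ and $F^2$ the ideal generated
by $\Omega$. Both are subcomplexes. We have $d\theta_j\in F^1$, and
$d\beta\equiv\sum\theta_i\wedge X_i\beta$ modulo $F^2$ for $\beta\in V$. Hence,
up to signs and shifts of degree,
$$
F^0/F^1\cong C^*(C^\infty(M))\,,\quad F^1/F^2\cong C^*(V)\,,\quad
F^2\cong C^*(C^\infty(M))\,.
$$
The complexes $F^0$, $F^0/F^1$ and $F^2$ have finite dimensional cohomology and
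Euler characteristic zero. For $F^0$ the latter holds because $X_1$ has no
zeros. By the long exact sequences, the same is true of $F^1$ and then of
$C^*(V)$.

Filter in the same way the complex of forms with distribution coefficients. The
middle quotient is now $C^*(V')$, where $V'$ is the space of distributional
sections of $N^*$. The inclusion of smooth forms induces an isomorphism in
cohomology for $F^0$ by de Rham's theorem, and for $F^0/F^1$ and $F^2$ by
Proposition \ref{prop:dyn}. By two applications of the five lemma,
$H^*(V)\to H^*(V')$ is an isomorphism. Finally, the bilinear form identifies
$C^{k-*}(V')$ with the dual of $C^*(V)$, so $H^{k-p}(V')=H^p(V)^*$.
\end{proof}

\begin{theorem}\label{thm:van}
Suppose that $H^0(V)=0$. If $k\leq2$, or if the action has moderate growth,
then $H^1(V)=0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma:dual} we have $H^k(V)=0$. For $k\leq2$ the result then
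follows from the vanishing of the Euler characteristic.

Assume moderate growth, and let $(c_i)$ be a $1$-cocycle. A $(k-1)$-cocycle
amounts to a tuple $(b^i)$ in $V$ with $\sum X_ib^i=0$. By Lemma
\ref{lemma:dual} it is enough to prove that, for every such tuple, the function
$$
F=\sum_i\{c_i,b^i\}
$$
has zero average. We will cut off $(b^i)$ on a single orbit ball, and correct
the error to high order.

Since $H^k(V)=0$, we can define by induction elements $b^i_J\in V$, indexed by
the words $J$ in the letters $1,\dots,k$, such that
\begin{equation}\label{eq:b}
b^i_\emptyset=b^i\,,\qquad \sum_iX_i\,b^i_{Jj}=-b^j_J\,.
\end{equation}
Let $y=y_m$, $R=R_m$ and $a$ be as in Definition \ref{def:mod}. For
$\beta\in V$ let $\tilde\beta(t)=(\phi_t^*\beta)(y)$. This is a function on
$\R^k$ with values in the fixed plane $N_y^*$. It satisfies
$$
\partial_i\tilde\beta=\widetilde{X_i\beta}\,,\qquad
\{\tilde\beta,\tilde\beta'\}(t)=\{\beta,\beta'\}(\phi_ty)\,,
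$$
and $|\tilde\beta(t)|\leq C_\beta R^a$ for $|t|\leq R$. Let $\chi\geq0$ be a
smooth function of integral $1$ supported in the unit ball, and let
$u(t)=\chi(t/R)$. Fix an integer $p>2a$ and set
$$
Y^i=\sum_{|J|\leq p}(\partial_Ju)\,\tilde b^i_J\,.
$$
By \eqref{eq:b} the divergence telescopes:
$$
\sum_i\partial_iY^i=\sum_i\sum_{|J|=p}(\partial_i\partial_Ju)\,\tilde b^i_J
=O(R^{a-p-1})\,.
$$
The form $\sum\tilde c_i\,dt_i$ is closed. Its primitive $B$ with $B(0)=0$ is
$O(R^{a+1})$ on $\{|t|\leq R\}$. Hence
$$
\int\sum_i\{\tilde c_i,Y^i\}\,dt=-\int\Big\{B,\sum_i\partial_iY^i\Big\}\,dt
=O(R^{k+2a-p})=o(R^k)\,.
$$
The functions $\{c_i,b^i_J\}$ are bounded on $M$, so the terms with
$J\neq\emptyset$ contribute $O(R^{k-1})$ to the left hand side. By unique
ergodicity the remaining term is
$$
\int u(t)F(\phi_ty)\,dt=R^k\Big(\int_MF\omega+o(1)\Big)\,,
$$
uniformly in $y$. Therefore $\int_MF\omega=0$.
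\end{proof}

\section{The case of codimension two}

\noindent In this section we prove Theorem \ref{thm:A}. We first consider a
(CF) action with $q\leq 2$ which has moderate growth or rank $k\leq2$, and we
show that it has a triangular coframe. If $q=0$ we take
$\theta_1,\dots,\theta_k$, and if $q=1$ we take
$\Omega,\theta_1,\dots,\theta_k$. For $q=2$ there are two cases, which
correspond to the integrable and to the contact case of \cite{F}.

\subsection{$H^0(V)\neq0$}\hfill

\smallskip
\noindent Let $\eta_1\in V$ be invariant and non-zero. By minimality it
vanishes nowhere, so there is $\eta_2\in V$ with $\eta_1\wedge\eta_2=\Omega$.
Then $\eta_1\wedge X_i\eta_2=0$, that is, $X_i\eta_2$ is a multiple of
$\eta_1$. Hence the coframe $\eta_1,\eta_2,\theta_1,\dots,\theta_k$ is
triangular.

\subsection{$H^0(V)=0$}\hfill

\smallskip
\noindent We show that this case does not occur. For each $j$ the tuple
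$(X_i\theta_j)_i$ is a $1$-cocycle with values in $V$. By Theorem
\ref{thm:van}, after subtracting elements of $V$, we may assume that the forms
$\theta_j$ are invariant. Then $\imath_{X_i}d\theta_j=0$, so $d\theta_j$ is the
product of $\Omega$ and an invariant, hence constant, function. After a linear
change of the generators,
$$
d\theta_1=c\,\Omega\,,\qquad d\theta_2=\dots=d\theta_k=0\,.
$$
Let $l$ be the number of closed forms among the $\theta_j$. Thus $l=k$ if
$c=0$, and $l=k-1$ otherwise.

These $l$ forms give a basis of $H^1(M,\R)$. Their classes are independent,
because $\int_Mdu(X_i)\,\omega=0$ for every function $u$. If $\eta$ is a closed
$1$-form, then $(\eta(X_i))_i$ is a cocycle. So, after adding an exact form,
the functions $\eta(X_i)$ are constant and $\eta$ is invariant. Then
$\eta-\sum\eta(X_j)\theta_j$ lies in $H^0(V)=0$. We have shown that
\begin{equation}\label{eq:betti}
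\dim H^1(M,\R)=l\,.
\end{equation}

As in \cite{HH}, we integrate the invariant representatives of a basis of
$H^1(M,\Z)$. We obtain a fibration $M\to\T^l$ which projects the action to a
transitive action by translations. It is surjective on fundamental groups, so
its fiber $F$ is connected. The stabilizer of $F$ in $\R^k$ acts minimally on
$F$.

If $c=0$, then $F$ is a surface, and we set $\bar M=M$ and $\Sigma=F$. If
$c\neq0$, then $F$ is a $3$-manifold, and $\theta_1$ restricts to a contact
form on $F$ with Reeb vector field $X_1$. By the theorem of Taubes \cite{T},
every Reeb vector field on a closed $3$-manifold has a closed orbit. By
Proposition \ref{prop:dyn}, $X_1$ then generates a free circle action on $M$.
We let $\bar M$ and $\Sigma$ be the quotients of $M$ and $F$ by this circle.

In both cases $\bar M\to\T^l$ is a bundle whose fiber is the closed surface
$\Sigma$. The closed form $\Omega$ descends to $\bar M$ and restricts to an
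area form on $\Sigma$. The monodromy is a minimal, area preserving action of
$\Z^l$ on $\Sigma$. Again an element with a fixed point acts as the identity.

A homeomorphism of a closed manifold of non-zero Euler characteristic has a
periodic point \cite{Fu}. So if $\Sigma$ were not a torus, $\Z^l$ would act
through a finite group, contrary to minimality. Hence $\Sigma=\T^2$. By the
Lefschetz formula every element acts on $H^1(\Sigma,\R)$ by a matrix in
$SL(2,\Z)$ with eigenvalue $1$. These matrices are unipotent and commute, so
they have a common non-zero fixed vector. Consider the exact sequence of real
cohomology groups
$$
0\to H^1(\T^l)\to H^1(\bar M)\to H^1(\Sigma)^{\Z^l}\to H^2(\T^l)\to
H^2(\bar M)\,.
$$
The last map is injective, as one sees by multiplying by $\Omega$ and
integrating over the fibers. Therefore $\dim H^1(\bar M)\geq l+1$. Since
$H^1(\bar M)$ injects into $H^1(M)$, this contradicts \eqref{eq:betti}.

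\subsection{Proof of Theorem \ref{thm:A}}\hfill

\smallskip
\noindent By the above and Proposition \ref{prop:nil}, the action is conjugate
to a translation action on a nilmanifold in case (a), and also whenever it is
(CF) and $k\leq2$ or $q\leq1$. Such translation actions have moderate growth.

In case (b) the free quotient is (CF) of rank $j\leq2$. So it has moderate
growth, and we are in case (a). In case (c) the action is (CF) by Theorem
\ref{thm:L}, and we may assume that $q=2$ and $j\geq3$. The Laplacian of the
free quotient is the restriction of $L$ to the $H_0$-invariant functions, so it
is an automorphism on those of zero average. By Proposition \ref{prop:growth}
we are again in case (a). In all cases the action is (GH) by Lemma
\ref{lemma:heat}. \qed

\section{The case of codimension three}

\noindent In this section we prove Theorem \ref{thm:B}. The manifold is the
suspension of a Cartan action of $\Z^2$ on $\T^3$ (see \cite{KS}). We act by a
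Weyl chamber wall, together with the Lyapunov direction which commutes with it.
We write $e(x)=e^{2\pi ix}$.

Let $\cO$ be the ring of integers of a totally real cubic field, with
embeddings $\sigma=(\sigma_1,\sigma_2,\sigma_3)$. Let $\cO^*$ be its dual for
the trace form, and $U$ the group of totally positive units. By Dirichlet's
theorem the vectors $\log\varepsilon=(\log\sigma_j(\varepsilon))_j$,
$\varepsilon\in U$, form a lattice in the plane $P=\{s_1+s_2+s_3=0\}$. Let
$$
G=\R^3\rtimes P\,,\qquad (x,s)(x',s')=(x+e^sx',s+s')\,,
$$
where $e^s$ acts coordinatewise. Let $\Gamma=\sigma(\cO)\rtimes\log U$. Then
$M=\Gamma\backslash G$ is a $\T^3$-bundle over $\T^2=P/\log U$, and $\Gamma$ is
not virtually nilpotent. The left invariant vector fields
$$
X=\partial_{s_2}-\partial_{s_3}\,,\qquad Y_j=e^{s_j}\partial_{x_j}
$$
satisfy $[X,Y_1]=0$, $[X,Y_2]=Y_2$ and $[X,Y_3]=-Y_3$. We consider the action of
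$\R^2$ generated by $X$ and $Y_1$. By Pesin's formula the flow of $X$ has
positive entropy.

\begin{lemma}
The action is (CF).
\end{lemma}

\begin{proof}
Expand a function along the fibers, as
$\sum_{m\in\cO^*}f_m(s)\,e(\sigma(m)\cdot x)$. The operator $Y_1$ multiplies
$f_m$ by $2\pi i\,e^{s_1}\sigma_1(m)$. The norm of $m\neq0$ is a non-zero
rational number with bounded denominator, so
$|\sigma_1(m)|\geq c\,|\sigma(m)|^{-2}$. Hence, if $f$ has zero average on
every fiber, termwise division gives a smooth solution of $Y_1u=f$ on $G$. It
is the only $\sigma(\cO)$-periodic solution with zero fiber averages, so it is
$\Gamma$-invariant. Thus $Y_1$ is invertible on the module of such functions.

It remains to show that $X$ is invertible on $C_0^\infty(\T^2)$. Let
$\varepsilon_1,\varepsilon_2$ be a basis of $U$ and
$l_i=\log\sigma_1(\varepsilon_i)$. The vector $X$ spans $P\cap\{s_1=0\}$, so it
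is proportional to $l_2\log\varepsilon_1-l_1\log\varepsilon_2$. The algebraic
numbers $\sigma_1(\varepsilon_1)$ and $\sigma_1(\varepsilon_2)$ are
multiplicatively independent. By the theorem of Baker and Feldman (\cite{B},
Theorem 3.1) there are $c,\gamma>0$ such that
$$
|n_1l_2-n_2l_1|\geq c\,(|n_1|+|n_2|)^{-\gamma}\qquad
\text{for all }(n_1,n_2)\in\Z^2\setminus\{0\}\,.
$$
So $X$ is a Diophantine vector field on $\T^2$.
\end{proof}

\begin{lemma}
The action is not (GH).
\end{lemma}

\begin{proof}
Fix $m\in\cO^*\setminus\{0\}$. For a function $F$ on $P$ let
$$
u_F(x,s)=\sum_{\varepsilon\in U}F(s+\log\varepsilon)\,
e(\sigma(\varepsilon m)\cdot x)\,.
$$
Up to a constant factor, $F\mapsto u_F$ is an isometry of $L^2(P)$ into
$L^2(M)$. Use the coordinates $s_1$ and $r=(s_2-s_3)/2$ on $P$. Then $X$ acts
on $F$ as $\partial_r$, and $Y_j$ as multiplication by
$2\pi i\,\sigma_j(m)e^{s_j}$. So $L$ acts as $-\partial_r^2+\mu(s_1)^2$, where
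$\mu(s_1)=2\pi|\sigma_1(m)|e^{s_1}$. Take
$$
F=\zeta(s_1)\,e^{-\mu(s_1)\langle r\rangle}\,,
$$
where $\zeta\neq0$ is smooth with compact support, and $\langle r\rangle$ is
smooth and equal to $|r|$ for $|r|\geq1$. Then $F\in L^2(P)$, and
$(-\partial_r^2+\mu^2)F$ is smooth with compact support. So $Lu_F$ is a locally
finite sum, hence it is smooth. However, $e^{ps_2}F\notin L^2(P)$ for large
$p$, so $Y_2^pu_F\notin L^2(M)$ and $u_F$ is not smooth.
\end{proof}

\noindent This proves Theorem \ref{thm:B} for $k=2$ and $q=3$. In general we
take $M\times\T^{q-3}\times\T^{k-2}$. We add to $X$ a constant vector field on
$\T^{q-3}$ such that the sum is Diophantine on $\T^2\times\T^{q-3}$; almost
every vector will do. The remaining generators are the coordinate fields of
$\T^{k-2}$. The sum of their squares is invertible on functions with zero
average along $\T^{k-2}$. On functions which are constant along $\T^{k-2}$ the
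two proofs above apply without change. \qed

\section{Rank and step}

\noindent In this section we prove Theorem \ref{thm:C}. We write $\g_1=\g$ and
$\g_{j+1}=[\g,\g_j]$. The lattice defines a rational structure on $\g$, and
rational ideals correspond to quotient nilmanifolds (\cite{R}, Chapter II).

\subsection{$k\geq3$}\hfill

\smallskip
\noindent Let $J$ be $(r-1)!$ times the nilpotent Jordan block of size $r$, so
that the entries of $e^{tJ}$ belong to $\Z[t]$. The filiform group
$$
F=\R^r\rtimes\R\,,\qquad (x,t)(x',t')=(x+e^{tJ}x',t+t')\,,
$$
has step $r$. Let now $\cO=\Z[\sqrt2]$, with embeddings $\sigma_1,\sigma_2$ and
trace dual $\cO^*$. The pair $(\sigma_1,\sigma_2)$ embeds $\cO^r\rtimes\cO$ as
a cocompact lattice $\Gamma$ in $G=F\times F$. The nilmanifold
$M=\Gamma\backslash G$ is a $\T^{2r}$-bundle over $\T^2$. For independent
vectors $w,w'\in\R^r$ consider, in the coordinates $(x_1,t_1,x_2,t_2)$, the
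commuting left invariant vector fields
$$
X_1=\partial_{t_2}\,,\qquad X_2=(e^{t_1J}w)\cdot\partial_{x_1}\,,\qquad
X_3=(e^{t_1J}w')\cdot\partial_{x_1}\,.
$$
We show that they generate a (GH) action for almost every pair $w,w'$ in the
unit ball.

The characters of the fiber are $e(\sigma_1(m)\cdot x_1+\sigma_2(m)\cdot x_2)$,
with $m\in(\cO^*)^r$. The operator $-X_2^2-X_3^2$ multiplies the coefficient of
index $m$ by $4\pi^2Q_m(t_1)$, where
$$
Q_m(t)=(\xi_m(t)\cdot w)^2+(\xi_m(t)\cdot w')^2\,,\qquad
\xi_m(t)=e^{tJ^\top}\sigma_1(m)\,.
$$
Let $|m|=|(\sigma_1(m),\sigma_2(m))|$ and let $I$ be a compact interval. For
$m\neq0$ we have $|\sigma_1(m)|\geq c/|m|$, hence $|\xi_m|\geq c_I/|m|$ on $I$.
The unit vector $\xi_m/|\xi_m|$ moves with speed at most $\|J\|$. Cut $I$ into
$O(1/\epsilon)$ intervals of length $\epsilon$. We see that the pairs $(w,w')$
for which $Q_m\leq\epsilon^2|\xi_m|^2$ somewhere on $I$ form a set of measure
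$O(\epsilon^{-1}\epsilon^2)=O(\epsilon)$. In particular, for almost every pair
no $Q_m$ vanishes on $I$. Now take $\epsilon=|m|^{-2r-1}$, which is summable.
By the Borel--Cantelli lemma, for almost every pair and every $I$,
$$
\min_IQ_m\geq c'_I\,|m|^{-4r-4}\qquad\text{for all }m\neq0\,.
$$

As in the previous section, termwise division shows that $X_2^2+X_3^2$ is
invertible on smooth functions with zero fiber averages. On the base $\T^2$ the
vector field $X_1$ has eigenvalues $2\pi i\,\sigma_2(m)$, $m\in\cO^*$, so it is
Diophantine. Hence every $f\in C_0^\infty(M)$ is of the form $\sum X_if_i$, and
the action is (GH) by Lemma \ref{lemma:heat}. For $k>3$ we take the product
with the translations of $\T^{k-3}$.

\subsection{$k=2$}\hfill

\smallskip
\noindent We construct invariant distributions by integration along orbits, as
in \cite{FF}.

\begin{lemma}\label{lemma:inv}
Let $\Gamma\backslash G$ be a nilmanifold and let $Z\in\g$ be a non-zero
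rational central element. Let $X,Y\in\g$ commute. Suppose that there is
$W\in\g$ with $[W,X]=Z$ and $[W,Y]=0$. Suppose also that either $Y=0$ or
$[T,Y]=Z$ for some $T\in\g$. Then $X$ and $Y$ have a common invariant
distribution which is not a multiple of the volume.
\end{lemma}

\begin{proof}
We treat the case $Y\neq0$; if $Y=0$, omit the variable $t$. Let $f\neq0$ be a
smooth function with $Zf=icf$, $c\neq0$. Let $\pi=e^{sX+tY}$ be the translation
operator, and let $m_{f,g}(s,t)=\langle\pi f,g\rangle$ for smooth $g$. We have
$$
W\pi=\pi\,(W+sZ)\,,\qquad T\pi=\pi\,(e^{-s\operatorname{ad}X}T+tZ)\,.
$$
The first identity expresses $s\,m_{f,g}$ in terms of matrix coefficients of
derivatives of $f$ and $g$. The second does the same for $t\,m_{f,g}$, with
factors which are polynomial in $s$. By iteration, $m_{f,g}$ is a Schwartz
function which depends continuously on $g\in C^\infty$. So
$\int\pi f\,ds\,dt$ defines an invariant distribution, which vanishes on
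constants.

Its pairing with $f$ is a positive multiple of $p_f(0,0)$, where the Schwartz
function $p_f(\xi,\eta)\geq0$ is the joint spectral density of $f$ for $X$ and
$Y$. Translating $f$ along $T$ shifts the marginal $\int p_f(\xi,\eta)\,d\xi$
by an arbitrary amount in $\eta$. So we may assume that $p_f(\xi_0,0)>0$ for
some $\xi_0$. Translating $f$ along $W$ shifts $p_f$ in $\xi$ alone, so we may
assume that $\xi_0=0$.
\end{proof}

\noindent Suppose that an abelian plane $\fa\subset\g$ generates a (GH) action
and that $\g_3\neq0$. The invariant distributions are the multiples of the
volume, and this property passes to quotient nilmanifolds. It is all that we
will use. In particular,
\begin{equation}\label{eq:min}
\fa\text{ lies in no proper rational subspace which contains }\g_2\,.
\end{equation}

For a non-zero rational $\lambda\in(\g_2/\g_3)^*$, let $\fr_\lambda$ be the
radical of the skew form $B_\lambda=\lambda([\cdot,\cdot])$ on $\g$. It is a
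proper rational subspace which contains $\g_2$. If $\fa\cap\fr_\lambda=0$, then
Lemma \ref{lemma:inv} applies in the quotient of $\g$ by
$\ker\lambda\subset\g_2$, which is impossible. So by \eqref{eq:min} the space
$\fa\cap\fr_\lambda$ is a line.

Let $B_\lambda$ and $B_{\lambda'}$ have maximal rank. Then $B_\lambda$ vanishes
on $\fr_{\lambda'}\times\fr_{\lambda'}$, since otherwise
$B_{\lambda'}+\epsilon B_\lambda$ would have larger rank for small $\epsilon$.
So $\fr_\lambda+\fr_{\lambda'}$ is isotropic for $B_\lambda$, hence proper. By
\eqref{eq:min}, $\fa\cap\fr_\lambda=\fa\cap\fr_{\lambda'}$. The rational
functionals of maximal rank span $(\g_2/\g_3)^*$. Therefore $\fa$ has a basis
$X,Y$ with $[\g,Y]\subset\g_3$.

Replace $\g$ by a rational quotient of least dimension among those with
$\g_3\neq0$, and $X,Y$ by their images. Every rational central line now
contains $\g_3$, so the center is the line $\g_3=\R Z$. By the Jacobi identity
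$[\g_2,Y]=0$. The centralizer of $\g_2$ is a proper rational subspace which
contains $\g_2$ and $Y$, so it does not contain $X$. Hence there is
$W\in\g_2$ with $[W,X]=Z$ and $[W,Y]=0$.

If $Y$ is not central, then $[T,Y]=Z$ for some $T$, and Lemma \ref{lemma:inv}
applies. If $Y$ is central, take any non-zero rational
$\lambda\in(\g_2/\g_3)^*$. Then $Y$ vanishes in $\g/\ker\lambda$, and
$X\notin\fr_\lambda$ by \eqref{eq:min}, so Lemma \ref{lemma:inv} applies in
that quotient. In both cases we have a contradiction, and Theorem \ref{thm:C}
is proved. \qed

\section{Some open questions}

\noindent In the proof of Theorem \ref{thm:A}(a) the growth hypothesis enters
only through Theorem \ref{thm:van}. A positive answer to the following question
would therefore classify all (CF) actions, and all (GH) actions, of codimension
two.

\begin{problem}
For a (CF) action of codimension two, does $H^0(V)=0$ always imply $H^1(V)=0$?
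\end{problem}

\noindent The examples of Theorems \ref{thm:B} and \ref{thm:C} suggest two
further problems.

\begin{problem}
Is every (CF) action of $\R^2$ on a $5$-manifold smoothly conjugate to a
homogeneous action on a solvmanifold?
\end{problem}

\begin{problem}
Characterize the (GH) translation actions on nilmanifolds by a Diophantine
condition on the distance from the annihilator of $\fa$ to the coadjoint orbits
which occur in $L^2(M)$.
\end{problem}

\end{document}
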